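\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Maximum modulus in Lipschitz domains]{Maximum modulus estimate for the Stokes equations in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bounded boundary data for which the solution of the nonstationary Stokes equations is bounded are characterized, in Lipschitz domains of dimension two and three and in $C^1$ domains of any dimension. The condition involves only the time oscillation of the harmonic potential of the normal component. The restriction on the dimension is sharp. For every $n\ge4$ there is a Lipschitz domain in $\R^n$ in which smooth boundary data produce an unbounded solution, for the stationary as well as the nonstationary equations.
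\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the maximum modulus of Stokes flows in nonsmooth domains. For stationary flows the estimate
\begin{equation}\label{AM}
\sup_\Om|u|\le C(\Om)\sup_{\pa\Om}|u|
\end{equation}
is classical when $\Om$ is smooth. Shen \cite{Sh1} proved it for Lipschitz domains in $\R^3$, following the work of Dahlberg and Kenig \cite{DK} on elastostatics. For Lipschitz domains in $\R^n$, $n\ge4$, the question has remained open. Dindo\v s and Maz'ya obtained \eqref{AM} in every dimension for domains with an isolated conical point, and the survey \cite{MS} takes this as evidence for the general Lipschitz case. The biharmonic analogue is known to fail for $n\ge4$ \cite{PV}.

For nonstationary flows, bounded data may produce an unbounded velocity even in the half space \cite{CC2}. Solonnikov proved the estimate for continuous tangential data in convex $C^{2+\alpha}$ domains (see \cite{CC2}). Chang and Choe \cite{CC1} treated $C^2$ domains. They showed that the normal velocity is bounded, and that the tangential velocity is bounded up to two explicit potentials of the normal data. They deduced boundedness when the normal data are Dini continuous in space \cite{CC1} or log-Dini continuous in time \cite{CC2}; see also \cite{CCK}. For zero boundary data, $L^\infty$ resolvent estimates are due to Abe, Giga and Hieber \cite{AGH} in $C^2$ domains, to Geng and Shen \cite{GS} in $C^1$ and planar Lipschitz domains, and to Shen \cite{Sh2} in Lipschitz domains in $\R^3$.

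We consider, for a bounded domain $\Om$ and $0<T\le\infty$,
\begin{equation}\label{main}
\begin{array}{ll}
u_t-\De u+\na p=0,\quad \dv u=0&\mbox{in }\Om\times(0,T),\\
u|_{t=0}=0,\qquad u=g&\mbox{on }\pa\Om\times(0,T).
\end{array}
\end{equation}
Here $g$ is bounded and $\int_{\pa\Om}g\cdot N=0$ for almost all $t$, where $N$ is the outward unit normal. We set $g=0$ for $t\le0$. The notion of solution is recalled in Section 2. Let $d(x)=\operatorname{dist}(x,\pa\Om)$, and let $\phi(\cdot,t)$ be the harmonic function with $\pa_N\phi=g\cdot N$. We define
$$
\omega(s)=\operatorname{ess\,sup}\big\{|\na\phi(x,t)-\na\phi(x,t-s)|:\ 0<t<T,\ d(x)\ge\sqrt s\,\big\},
$$
with $\omega(s)=0$ if there is no such $x$. Our first result is the following.

\begin{theo}\label{thm1}
Let $\Om$ be a bounded Lipschitz domain in $\R^2$ or $\R^3$, or a bounded $C^1$ domain in $\R^n$. There are $\alpha>0$ and $C$, depending only on $\Om$, such that the solution of \eqref{main} satisfies almost everywhere
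\begin{equation}\label{pointwise}
|u(x,t)|\le C\|g\|_\infty+C\int_0^\infty\min\Big(\frac{d(x)}{\sqrt s},\frac{\sqrt s}{d(x)}\Big)^{\alpha}\omega(s)\frac{ds}s.
\end{equation}
Moreover, $u$ is bounded if and only if $\omega$ is bounded, and
\begin{equation}\label{twosided}
C^{-1}\sup_s\omega(s)\le\|u\|_\infty\le C\big(\|g\|_\infty+\sup_s\omega(s)\big).
\end{equation}
\end{theo}

Estimate \eqref{pointwise} takes the place of the splitting into normal and tangential velocity in \cite{CC1}, which we do not attempt on a rough boundary. In a $C^{1,\gamma}$ domain, the single layer representation shows that $\na\phi$ is bounded for Dini continuous normal data, so the Dini criterion is a special case of Theorem \ref{thm1}. The same representation gives $|\na\phi_h|\le C\|h\|_\infty\log(2+1/d)$ for the solution $\phi_h$ with bounded Neumann data $h$. Hence the log-Dini condition of \cite{CC2} can be weakened.

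\begin{coro}
If $\Om$ is as in Theorem \ref{thm1} and $g\cdot N=0$, then $\|u\|_\infty\le C\|g\|_\infty$. If $\Om$ is $C^{1,\gamma}$ and $|(g(y,t)-g(y,t-s))\cdot N(y)|\le M/\log(2+1/s)$ for all $y$, $t<T$ and $s>0$, then $\|u\|_\infty\le C(\|g\|_\infty+M)$.
\end{coro}

One would like Theorem \ref{thm1} in all Lipschitz domains. This is false, and so is \eqref{AM}.

\begin{theo}\label{thm2}
Let $n\ge4$. There are a bounded Lipschitz domain $\Om\subset\R^n$, whose boundary is smooth except at one point, and smooth data $g_0$ with zero flux, vanishing near that point, with the following properties.

{\rm(i)} The stationary solution $U\in H^1(\Om)$ with data $g_0$ is unbounded.

{\rm(ii)} Let $\vartheta$ be smooth, with $\vartheta=0$ for $t\le0$ and $\vartheta=1$ for $t\ge1$. For $g=\vartheta(t)g_0$ and $T=\infty$, the function $\omega$ is bounded, but $u(\cdot,t)$ is unbounded for every large $t$.
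\end{theo}

The idea behind Theorem \ref{thm2} is that of a Pitot tube. Thin parts of an obstacle in $\R^3$ carry a large pressure. If many of them are connected by pipes to one orifice, the fluid passes through the orifice much faster than the ambient flow (Section 4). Repeating the obstacle at all scales gives an unbounded flow, and one more dimension allows us to turn the obstacles into a Lipschitz graph (Section 5).

\section{The Neumann problem and the stationary problem}

In this section and the next, $\Om$ is as in Theorem \ref{thm1}. We write $\Om_r(x)=\Om\cap B_r(x)$, $\Sigma_\ell=\{x\in\Om:d(x)<\ell\}$ and
$$
\|f\|_{(r)}=\sup_{x}r^{-n/2}\|f\|_{L^2(\Om_r(x))}.
$$
For $r\le R$ we have $\|f\|_{(R)}\le C\|f\|_{(r)}\le C(R/r)^{n/2}\|f\|_{(R)}$. We denote by $\PP$ the Helmholtz projection onto $L^2_\si(\Om)$, by $A$ the Stokes operator in $L^2_\si(\Om)$, and put $\QQ=I-\PP$.

We use three known facts. The first is the Ne\v cas inequality \cite{Ga},
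\begin{equation}\label{necas}
\inf_c\|p-c\|_{L^2(\Om_r(x))}\le C\|\na p\|_{H^{-1}(\Om_{Cr}(x))}.
\end{equation}

The second is the $L^2$ theory in Lipschitz domains \cite{JK,FKV,MW}. For a harmonic function, the nontangential maximal function of the gradient is controlled in $L^2$ by the Neumann data. For a stationary Stokes flow, those of the gradient and the normalized pressure are controlled by the $H^1$ norm of the Dirichlet data. We need the usual local forms, obtained by applying these estimates in coordinate cylinders and averaging over their size. For $y\in\pa\Om$ and $\ell\le r\le r_0(\Om)$,
\begin{equation}\label{rel1}
\frac1\ell\int_{\Om_r(y)\cap\Sigma_\ell}|\na\psi|^2\le\frac Cr\int_{\Om_{Cr}(y)}\big(|\na\psi|^2+r^2|\De\psi|^2\big)+C\int_{\pa\Om\cap B_{Cr}(y)}|\pa_N\psi|^2.
\end{equation}
If $(v,p)$ is a stationary Stokes flow in $\Om_{Cr}(y)$ with $v=0$ on $\pa\Om$, then
\begin{equation}\label{rel2}
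\int_{\pa\Om\cap B_r(y)}(|\na v|^2+|p|^2)\le\frac Cr\int_{\Om_{Cr}(y)}(|\na v|^2+|p|^2).
\end{equation}
Also, the stationary Dirichlet problem with zero-flux data $g\in L^2(\pa\Om)$ has a solution $Sg$, and $S$ is bounded into $L^2(\Om)$. We have $\QQ Sg=\na\phi_g$, where $\phi_g$ is harmonic with $\pa_N\phi_g=g\cdot N$.

The third fact is that there is $q>n$ with the following property \cite{BS,DM,MW}. If $(w,\pi)\in H^1_0\times L^2$ solves $-\De w+\na\pi=G$, $\dv w=k$, and $\int\pi=0$, then
\begin{equation}\label{W}
\|\na w\|_s+\|\pi\|_s\le C(\|G\|_{W^{-1,s}}+\|k\|_s),\qquad q'\le s\le q.
\end{equation}
This is the only place where we need more than a Lipschitz boundary. We put $\alpha=1-n/q$.

If $g$ is smooth in $t\in\R$, the solution of \eqref{main} is
\begin{equation}\label{sol}
u(t)=Sg(t)-\int_0^\infty e^{-sA}\PP Sg_t(t-s)\,ds.
\end{equation}
Thus $u-Sg$ is the energy solution with zero boundary values, and $\QQ u=\na\phi$. By $L^2$ maximal regularity, $g\mapsto u$ extends to a bounded map from $L^2(\pa\Om\times(0,T))$ to $L^2(\Om\times(0,T))$ for finite $T$. This defines $u$ in general.

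The next lemma is a variant of the pressure estimates in \cite{GS}.

\begin{lemm}\label{layer}
Let $H\in L^2(\Om)$ vanish outside $\Sigma_\ell$, and let $\na\theta=\QQ H$. For $R\ge\ell$ and $x\in\Om$,
\begin{equation}\label{layer1}
\inf_cR^{-n/2}\|\theta-c\|_{L^2(\Om_R(x))}\le C(\ell R)^{1/2}\|H\|_{(R)}.
\end{equation}
If $d(x)\ge2\ell$, then $|\na\theta(x)|\le C\ell\,d(x)^{-1}\|H\|_{(\ell)}$.
\end{lemm}

\begin{proof}
Let $k$ be supported in $\Om_R(x)$, with mean zero and $\|k\|_2=R^{-n/2}$. Let $-\De\psi=k$, $\pa_N\psi=0$. Then $\int k\theta=\int H\cdot\na\psi$ and $\|\na\psi\|_2\le CR^{1-n/2}$.

Let $r\ge R$, let $G$ vanish in $B_r(x)$, and let $\na\xi=\QQ G$. Then $\int G\cdot\na\psi=\int k\xi$. The De Giorgi--Nash estimate for the Neumann problem bounds this by $C(R/r)^\beta r^{1-n/2}\|G\|_2$ for some $\beta>0$. Hence
$$
\|\na\psi\|_{L^2(\Om\setminus B_r(x))}\le Cr^{1-n/2}(R/r)^\beta.
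$$
Put $E_0=\Om_{2R}(x)$ and $E_j=\Om_{2r}(x)\setminus B_r(x)$, where $r=2^jR$. Covering $E_j\cap\Sigma_\ell$ by boundary balls of radius $cr$ and using \eqref{rel1}, we get
$$
\|\na\psi\|_{L^2(E_j\cap\Sigma_\ell)}\le C(\ell/r)^{1/2}r^{1-n/2}2^{-j\beta}.
$$
(If $\ell\ge cr$, \eqref{rel1} is not needed.) The set $E_j\cap\Sigma_\ell$ is covered by $C(r/R)^{n-1}$ balls of radius $R$, so $\|H\|_{L^2(E_j)}\le Cr^{(n-1)/2}R^{1/2}\|H\|_{(R)}$. Multiplying and summing over $j$ proves \eqref{layer1}.

For the last assertion take $R=d(x)/2$. Then $\theta$ is harmonic in $B_R(x)$, and $\|H\|_{(R)}\le C(\ell/R)^{1/2}\|H\|_{(\ell)}$.
\end{proof}

\begin{lemm}\label{phi}
For every $\ell>0$, $\|\na\phi_g\|_{(\ell)}\le C\|g\|_\infty+C\sup_{d\ge\ell}|\na\phi_g|$.
\end{lemm}

\begin{proof}
Let $R=\Lambda\ell$. If $2R\le r_0$, then \eqref{rel1} gives
$$
\|\na\phi_g\|_{(R)}^2\le C\sup_{d\ge\ell}|\na\phi_g|^2+C\Lambda^{-1}\big(\|\na\phi_g\|_{(R)}^2+\|g\|_\infty^2\big).
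$$
We fix $\Lambda$ large and absorb. If $2R>r_0$, we use $\|\na\phi_g\|_2\le C\|g\|_\infty$.
\end{proof}

\begin{lemm}\label{local}
Let $y\in\pa\Om$, $r\le\operatorname{diam}\Om$ and $|\la|r^2\le C_0$. Let $(v,p)\in H^1_0\times L^2$ satisfy $\dv v=0$, and $\la v-\De v+\na p=\la f$ in $\Om_{2r}(y)$. Then, with $C=C(\Om,C_0)$,
$$
r^{-n/q}\big\||\na v|+|p|\big\|_{L^q(\Om_r(y))}\le Cr^{-n/q'}\big\||\na v|+|p|\big\|_{L^{q'}(\Om_{2r}(y))}+Cr|\la|\|f\|_\infty.
$$
\end{lemm}

\begin{proof}
Let $\eta$ be a cut-off function between two balls centered at $y$. We apply \eqref{W} to $(\eta v,\eta p)$, for which
$$
G=\la\eta(f-v)-2\na v\na\eta-v\De\eta+p\na\eta,\qquad k=v\cdot\na\eta.
$$
The mean of $\eta p$ is estimated by H\"older's inequality. Functions vanishing outside $\Om$ satisfy the scale invariant Sobolev--Poincar\'e inequality on these balls. Therefore the scaled $L^s$ norm of $|\na v|+|p|$ on the larger ball, together with $r|\la|\|f\|_\infty$, controls the scaled $L^{\tilde s}$ norm on the smaller one, provided $s\le\tilde s\le q$ and $1/\tilde s>1/s-1/n$. Finitely many steps lead from $q'$ to $q$.
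\end{proof}

For $n=3$ the following lemma is Shen's theorem. The proof follows \cite{DK,Sh1}.

\begin{lemm}\label{stat}
$\|Sg\|_\infty\le C\|g\|_\infty$.
\end{lemm}

\begin{proof}
Let $d=d(x)$, and let $k$ be a vector field supported in $B_{d/2}(x)$ with $\|k\|_2=d^{-n/2}$. Solve $-\De w+\na\pi=k$, $\dv w=0$, with $w\in H^1_0$ and $\int\pi=0$. Morrey's inequality gives $\|k\|_{W^{-1,q'}}\le Cd^\alpha$, so $\|\na w\|_{q'}+\|\pi\|_{q'}\le Cd^\alpha$.

For $y\in\pa\Om$ and $r=c|y-x|$, Lemma \ref{local} and \eqref{rel2} give
$$
\int_{\pa\Om\cap B_r(y)}(|\na w|+|\pi|)\le Cr^{n-1-n/q'}d^\alpha=C(d/r)^\alpha.
$$
Summing over dyadic shells around $x$, we find $\int_{\pa\Om}(|\na w|+|\pi|)\le C$. Hence
$$
\Big|\int k\cdot Sg\Big|=\Big|\int_{\pa\Om}g\cdot(\pa_Nw-\pi N)\Big|\le C\|g\|_\infty.
$$
This bounds the $L^2$ average of $Sg$ on $B_{d/2}(x)$, and the interior estimate bounds $Sg(x)$.
\end{proof}

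\section{Maximum modulus estimate in Lipschitz and $C^1$ domains}

Theorem \ref{thm1} will follow from a pointwise resolvent estimate. The field $F$ below is in general unbounded, so the results of \cite{GS,Sh2} do not apply to it. From \cite{AGH,GS} we take the idea of absorbing the pressure on balls much larger than $|\la|^{-1/2}$.

\begin{lemm}\label{key}
Let $g\in L^\infty(\pa\Om)$ have zero flux, $f=Sg$ and $F=\PP f=f-\na\phi_g$. For $\la\ne0$ with $|\arg\la|\le3\pi/4$, put
$$
\ell=|\la|^{-1/2},\qquad v=v_\la=\la(\la+A)^{-1}F,\qquad m=\|g\|_\infty+\|F\|_{(\ell)}.
$$
Then $|v(x)|\le Cm(d(x)/\ell)^\alpha$ in $\Om$, and $|v(x)-F(x)|\le Cm\ell/d(x)$ if $d(x)\ge\ell$.
\end{lemm}

\begin{proof}
Let $\la v-\De v+\na p=\la F$. The pair $(v,p+\la\phi_g)$ solves the same system with right side $\la f$. By Lemma \ref{stat} and the harmonicity of $\phi_g$, we have $|f|\le Cm$ in $\Om$ and $|F|\le Cm$ where $d\ge\ell$.

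Let $\ell_0$ be small and fixed. If $\ell\ge\ell_0$, the energy estimate, Lemma \ref{local} with $r=\operatorname{diam}\Om$, and Morrey's inequality give $|v|\le C|\la|d^\alpha\|g\|_\infty$. Both assertions follow. So we assume $\ell<\ell_0$.

\emph{Step 1: the pressure.} Take $\zeta_0\in C_c^\infty(\Om)$ equal to $1$ outside $\Sigma_\ell$. Write $1-\zeta_0=\sum_{j\ge1}\zeta_j$, where $\zeta_j$ vanishes outside $\Sigma_\ell\cap B_j$, the $B_j$ are boundary balls of radius $3\ell$ with bounded overlap, and $|\na\zeta_j|\le C/\ell$. By \eqref{necas} there are constants $p_j$ with
$$
\ell\|p-p_j\|_{L^2(\Om\cap B_j)}\le C\big\||F|+|v|+\ell|\na v|\big\|_{L^2(\Om\cap CB_j)}.
$$
Put $\tilde p=\zeta_0p+\sum\zeta_jp_j$ and $W_{ik}=\pa_kv_i-\pa_iv_k$, so that $\De v=\dv W$. Then $\na\tilde p=\la(F-v)+\dv(\zeta_0W)+H$, where
$$
H=-(1-\zeta_0)\la(F-v)-W\na\zeta_0-\sum_j(p-p_j)\na\zeta_j.
$$
Both $F-v$ and $\dv(\zeta_0W)$ belong to $L^2_\si$. Hence $\na\tilde p=\QQ H$, and $H$ vanishes outside $\Sigma_\ell$. Setting $M_R=\|v\|_{(R)}+\ell\|\na v\|_{(R)}$, we have for $R\ge\ell$
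\begin{equation}\label{H}
\ell^2\|H\|_{(R)}+\ell\|p-\tilde p\|_{(R)}\le C(M_R+\|F\|_{(R)}).
\end{equation}

\emph{Step 2: local energy.} Let $R=\Lambda\ell$ with $\Lambda\ge1$. By \eqref{layer1} and \eqref{H}, for each $x$ there is a constant $c$ with
$$
R^{-n/2}\|p-c\|_{L^2(\Om_{2R}(x))}\le C\Lambda^{1/2}\ell^{-1}(M_R+\|F\|_{(R)}).
$$
Test the equation with $\eta^2\bar v$, where $\eta$ is a cut-off between $B_R(x)$ and $B_{2R}(x)$. Since $|\arg\la|\le3\pi/4$,
$$
\int\eta^2(|\la||v|^2+|\na v|^2)\le C\int_{\Om_{2R}(x)}\Big(|\la||F|+\frac{|\na v|+|p-c|}R\Big)|v|.
$$
Multiplying by $\ell^2R^{-n}$ and taking the supremum over $x$, we get
$$
M_R^2\le C\|F\|_{(R)}M_R+C\Lambda^{-1/2}M_R^2.
$$
For a fixed large $\Lambda$ this yields $M_\ell\le Cm$. Then \eqref{H} and Lemma \ref{layer} give
\begin{equation}\label{gradp}
|\na p(x)|\le Cm/(\ell\,d(x))\qquad\mbox{if }d(x)\ge2\ell.
\end{equation}

\emph{Step 3: pointwise bounds.} By \eqref{necas}, the $L^2$ mean oscillation of $p+\la\phi_g$ on boundary balls of radius $10\ell$ is at most $Cm/\ell$. Lemma \ref{local} with $r=5\ell$ and Morrey's inequality give $|v|\le Cm(d/\ell)^\alpha$ where $d\le4\ell$. This proves both assertions there.

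Now let $d=d(x)\ge4\ell$. In $B_{d/2}(x)$ the field $h=\na p-\De f$ is harmonic, and $|h|\le Cm/(\ell d)$ by \eqref{gradp} and interior estimates for $f$. The field $z=F-v-h/\la$ satisfies $\la z=\De z$, and its $L^2$ average on this ball is at most $Cm$. Iterating Caccioppoli's inequality gives
$$
\|z\|_{L^2(B_{d/4}(x))}\le C_k(\ell/d)^k\|z\|_{L^2(B_{d/2}(x))}
$$
for every $k$. The interior estimate on $B_\ell(x)$ then gives $|z(x)|\le Cm\ell/d$. Thus $|F(x)-v(x)|\le Cm\ell/d$, and in particular $|v(x)|\le Cm$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm1}.}
Convolution in time with a mollifier supported in $(0,\ep)$ commutes with the solution operator. It does not increase $\|g\|_\infty$, $\|u\|_\infty$ or $\omega$. So we may assume that $g$ is smooth in time. Integration by parts in \eqref{sol} gives
$$
u(t)=Sg(t)+\int_0^\infty Ae^{-sA}F_s\,ds,\qquad F_s=\PP S\big(g(t-s)-g(t)\big).
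$$
By Lemmas \ref{phi} and \ref{stat}, $\|F_s\|_{(\sqrt s)}\le Cm_s$, where $m_s=\|g\|_\infty+\omega(s)$.

Let $\Gamma$ consist of the arc $|\la|=1/s$, $|\arg\la|\le3\pi/4$, and the two rays $|\la|\ge1/s$, $|\arg\la|=3\pi/4$. With $v_\la=\la(\la+A)^{-1}F_s$,
$$
Ae^{-sA}F_s=\frac1{2\pi i}\int_\Gamma e^{\la s}(F_s-v_\la)\,d\la=-\frac1{2\pi i}\int_\Gamma e^{\la s}v_\la\,d\la.
$$
On $\Gamma$ the number $m$ of Lemma \ref{key} is at most $C(|\la|s)^{n/4}m_s$. Using the first integral if $d(x)\ge\sqrt s$ and the second otherwise, we obtain
$$
|Ae^{-sA}F_s(x)|\le\frac{Cm_s}s\min\Big(\frac{d(x)}{\sqrt s},\frac{\sqrt s}{d(x)}\Big)^\alpha.
$$
With Lemma \ref{stat}, this proves \eqref{pointwise} and the upper bound in \eqref{twosided}.

Conversely, let $M=\|u\|_\infty<\infty$. Fix $t$ and $s$, and put $\ell=\sqrt s/2$, $X=u(t)-u(t-s)$ and $V=\int_{t-s}^tu$. Then $X-\De V+\na P=0$ with $P$ harmonic, $|X|\le2M$ and $|V|\le4\ell^2M$. For each fixed $c>0$, interior estimates for the stationary system give
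$$
\ell^{-1}|\na V|+|\na P|\le CM\qquad\mbox{where }d\ge c\ell.
$$
Since $\Om$ is Lipschitz, any two points $x,y$ of $\{d\ge\ell/2\}$ are joined in $\{d\ge c\ell\}$ by a curve of length at most $C|x-y|$. So the restriction of $P$ to $\{d\ge\ell/2\}$ has an extension $\tilde P$ with $|\na\tilde P|\le CM$.

Take $\zeta_0$ as in Step 1, supported in $\{d\ge\ell/2\}$, and let $W_{ik}=\pa_kV_i-\pa_iV_k$. The field $H=X+\na\tilde P-\dv(\zeta_0W)$ vanishes outside $\Sigma_\ell$, and $|H|\le CM$. Moreover
$$
\na\phi(t)-\na\phi(t-s)=\QQ X=\QQ H-\na\tilde P.
$$
By Lemma \ref{layer} this is bounded by $CM$ where $d\ge\sqrt s$. Hence $\omega(s)\le CM$. \hfill$\Box$

\section{Flow past an obstacle in $\R^3$}

Let $\V$ be the completion of the solenoidal fields in $C_c^\infty(\R^3)$ in the norm $\|\na\cdot\|_2$. For a compact set $K$, let $\V(K)$ be the closure of those supported outside $K$. Suppose that $K$ has connected complement and is smooth, or is a finite union of boxes and rectangles. Then $\V(K)$ consists of the elements of $\V$ with zero trace on $K$ \cite[Chapter III]{Ga}.

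Given a vector $e$, take a smooth solenoidal field $\tilde e$ which vanishes near $K$ and equals $e$ near infinity. The \emph{flow past $K$ with velocity $e$} is the field $U_e\in\tilde e+\V(K)$ with $\int\na U_e\cdot\na\varphi=0$ for all $\varphi\in\V(K)$. The following lemma is the key to Theorem \ref{thm2}.

\begin{lemm}\label{pitot}
For every $C_0$ there is a compact set $K\subset\R^3$, the closure of a smooth open set, with connected complement, such that $|U_{e_3}|>C_0$ at some point outside $K$.
\end{lemm}

We first record a barrier estimate.

\begin{lemm}\label{barrier}
Let $(y,z)\in\R^2\times\R$ and $R>2\rho$. Let $h\ge0$ be harmonic in $\{\rho<|y|<R,\ |z|<R\}$, continuous up to the boundary, and at least $\kappa$ on $|y|=R$. Then $h(y,0)\ge c\kappa/\log(R/\rho)$ for $|y|=2\rho$.
\end{lemm}

\begin{proof}
The function $\log(|y|/\rho)-R^{-2}\log(R/\rho)(2z^2-|y|^2+\rho^2)$ is harmonic. It is at most $2\log(R/\rho)$ on $|y|=R$ and at most $0$ on the rest of the boundary. It is at least $\log2$ at the points in question. The maximum principle concludes the proof.
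\end{proof}

\noindent{\bf Proof of Lemma \ref{pitot}.}
Let $M$ be a large integer, $a=M^{-1/2}$ and $\ep=a^{1/8}$. Constants are independent of $M$, and $o(\cdot)$ refers to $M\to\infty$. In the plane $x_3=0$ consider the comb
$$
K_0=\big([0,M+1]\times[-1,1]\big)\cup\bigcup_{k=1}^M\big([k-a,k+a]\times[0,4]\big).
$$
Under it we attach the pipes
\begin{align*}
Z_0&=[\tfrac12,M+\tfrac12]\times[-\ep,\ep]\times[-\ep,0],\\
Z_k&=[k-\ep a,k+\ep a]\times[0,3]\times[-\ep a,0],\qquad1\le k\le M.
\end{align*}
Put $Z=\bigcup_{k\ge0}Z_k$ and $K_1=K_0\cup Z$.

\emph{Step 1: the flat comb.} Let $h$ be harmonic outside $K_0$, with $h=0$ on $K_0$ and $h\to1$ at infinity. We use the classical Papkovich--Neuber solution
$$
u_0=he_3-x_3\na h,\qquad p_0=-2\pa_3h.
$$
It solves the Stokes equations outside $K_0$ and vanishes on $K_0$. It has finite energy, since $\int x_3^2|\na^2h|^2\le C\int|\na h|^2$. At points of $K_0$ at distance $\rho$ from its edge, reflection gives $|\na^jh|+|\na^ju_0|\le C_j\rho^{-j}$ in both half balls of radius $\rho/2$. On the upper face of $K_0$,
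$$
{\bf t}_0:=\pa_3u_0-p_0e_3=2(\pa_3h)e_3.
$$

Let $y_{kl}=(k,2+2al,0)$ for $1\le k\le M$ and $0\le l\le1/(4a)$. We claim that
\begin{equation}\label{hopf}
\frac c{a\log^2M}\le\pa_3h(y_{kl})\le\frac Ca.
\end{equation}
Only the lower bound needs proof. Comparison with the potential of a ball gives $h\ge1/2$ at distance at least $10M$ from $(k,0,0)$. Lemma \ref{barrier} around the $x_1$ axis, with $\rho=5$ and $R=10M$, gives $h(k,0,10)\ge c/\log M$. By Harnack's inequality, the same bound holds on the cylinder of radius $1/4$ and length $1/2$ around the $k$th tooth, centered at $y_{kl}$. Lemma \ref{barrier} with $\rho=a$ and $R=1/4$ gives $h(y_{kl}+2ae_3)\ge c/\log^2M$. Harnack's inequality and Hopf's lemma, at scale $a$, yield \eqref{hopf}.

\emph{Step 2: solid pipes.} Let $u_1$ be the flow past $K_1$ with velocity $e_3$, and $p_1$ its pressure. Below $K_0$ we have $u_0=\operatorname{curl}\Psi$, where $\Psi=\int_0^{x_3}(u_0^2,-u_0^1,0)\,dx_3$.

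Put $\rho_0=1$ and $\rho_k=a$ for $k\ge1$. Let $\chi_k$ be a cut-off equal to $1$ near $Z_k$ and supported within distance $\ep\rho_k$ of it. Let $\chi=1-\prod_k(1-\chi_k)$. On the part of $\operatorname{supp}\chi_k$ below the plane, $|\na^j\Psi|\le C(\ep\rho_k)^{2-j}/\rho_k$ for $j\le2$. Let $z=\operatorname{curl}(\chi\Psi)$ for $x_3<0$ and $z=0$ for $x_3\ge0$. Then $z\in\V$, $z=u_0$ on $K_1$, and
$$
\|\na z\|_2^2\le CM\ep^2+CMa^{-2}(\ep a)^2\le CM\ep^2.
$$
Now $u_1-u_0+z\in\V(K_1)$, while $u_1-u_0$ is orthogonal to $\V(K_1)$. Hence $\|\na(u_1-u_0)\|_2\le\|\na z\|_2$. By the Ne\v cas inequality in the half space, we can normalize $p_1$ so that
\begin{equation}\label{close}
\int_{x_3>0}\big(|\na(u_1-u_0)|^2+|p_1-p_0|^2\big)\le CM\ep^2.
\end{equation}

Let ${\bf t}_1=\pa_3u_1-p_1e_3$ on the upper face. Let $e_{kl}$ be the supremum of $|{\bf t}_1-{\bf t}_0|$ on the disc of radius $a/2$ about $y_{kl}$. Boundary regularity in the disjoint half balls $B_a^+(y_{kl})$ and \eqref{close} give $\sum a^3e_{kl}^2\le CM\ep^2$. So for at least $M/2$ values of $k$ there is $l$ with $e_{kl}\le C\ep/a$.

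Divide the range in \eqref{hopf} into at most $\log^2M$ intervals whose endpoints have ratio $1+1/\log M$. We obtain a number $P\ge c/(a\log^2M)$ and $m\ge cM/\log^2M$ points $y_{kl}$, on different teeth, at which $2\pa_3h=P(1+o(1))$ and $e_{kl}\le C\ep/a$. Put
$$
a_1=(\ep a)^{4/3},\qquad b=m^{1/3}a_1,
$$
so that $a_1=o(\ep a)$ and $b=o(\ep)$. The open discs of radius $a_1$ in $K_0$ about the $m$ selected points are called \emph{taps}. The open disc $\mathcal O$ of radius $b$ about $(3/2,0,0)$ is the \emph{orifice}.

The oscillation of ${\bf t}_0$ on a tap is at most $Ca_1/a^2$. On $\mathcal O$ we have $|{\bf t}_0|\le C$, and $|{\bf t}_1-{\bf t}_0|\le C\ep/a$ by \eqref{close} and boundary regularity at unit scale. All these errors are $o(P)$. Thus
\begin{equation}\label{traction}
{\bf t}_1=Pe_3+o(P)\ \mbox{ on the taps},\qquad{\bf t}_1=o(P)\ \mbox{ on }\mathcal O.
\end{equation}

\emph{Step 3: hollow pipes.} Let $K_2$ be $K_0\cup\pa Z$ with the taps and the orifice removed. Let $u_2$ be the flow past $K_2$ with velocity $e_3$, and let $w=u_2-u_1\in\V(K_2)$. For $\varphi\in\V(K_2)$, integration by parts outside $K_1$ gives
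$$
\int\na w\cdot\na\varphi=-\int\na u_1\cdot\na\varphi=\int_{\rm taps}{\bf t}_1\cdot\varphi+\int_{\mathcal O}{\bf t}_1\cdot\varphi.
$$
Since $\varphi$ is solenoidal in $Z$, we have $\int_{\rm taps}\varphi_3=-\int_{\mathcal O}\varphi_3=:Q(\varphi)$. Also $\varphi$ vanishes on an annulus around each disc. So the trace and Poincar\'e inequalities, in disjoint half balls, give
$$
\int_{\rm taps}|\varphi|+\int_{\mathcal O}|\varphi|\le C(m^{1/2}a_1^{3/2}+b^{3/2})\|\na\varphi\|_2=2Cb^{3/2}\|\na\varphi\|_2.
$$
With \eqref{traction} we obtain
\begin{equation}\label{flux}
\Big|\int\na w\cdot\na\varphi-PQ(\varphi)\Big|\le o(1)Pb^{3/2}\|\na\varphi\|_2.
\end{equation}

\emph{Step 4: a test field.} We construct $\varphi\in\V(K_2)$ with $Q(\varphi)=1$ and $\|\na\varphi\|_2^2\le Cb^{-3}$.

Consider a chain of balls $B_i$ outside $K_2$, of radii $r_i$ and with bounded overlap, such that $B_i\cap B_{i+1}$ contains a ball of radius comparable to both $r_i$ and $r_{i+1}$. Let $\beta_i$ be a standard bump of mass one in $B_i$. By Bogovski\u\i's theorem, $\beta_i-\beta_{i+1}$ is the divergence of a field supported in $B_i\cup B_{i+1}$ with energy at most $Cr_i^{-3}$. The sum of these fields along a closed chain is solenoidal and carries unit flux around the chain.

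For each selected tooth $k$ we take a closed chain made of two parts. Between the sizes listed below, the radii change geometrically.

The first part starts in $Z_0$ near $x_1=k$ with radius of order $\ep$. It runs along $Z_k$ with $O(1/(\ep a))$ balls of radius of order $\ep a$, passes up through the tap with radius $a_1/2$, and ends at a unit ball above the tooth. Its energy is at most $C((\ep a)^{-4}+a_1^{-3})\le Ca_1^{-3}$. The first parts for different $k$ have bounded overlap.

The second part returns above the comb with $O(M)$ unit balls, passes down through $\mathcal O$ with radius $b/2$, and runs along $Z_0$ with $O(M/\ep)$ balls of radius of order $\ep$. Its energy is at most $C(b^{-3}+M\ep^{-4})$. This is at most $Cb^{-3}$, because $b^3\le M\ep^4a^4=\ep^4/M$.

Let $\varphi$ be the average of the $m$ resulting fields. Then $Q(\varphi)=1$, and
$$
\|\na\varphi\|_2^2\le C(m^{-1}a_1^{-3}+b^{-3})\le Cb^{-3}.
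$$

\emph{Step 5: conclusion.} Inserting this $\varphi$ in \eqref{flux} gives $\|\na w\|_2\ge cPb^{3/2}$. Inserting $w$ then gives
$$
PQ(w)\ge\tfrac12\|\na w\|_2^2\ge cP^2b^3.
$$
Since $u_1=0$ on $\mathcal O$, at some point of $\mathcal O$ we have
$$
|u_2|\ge cPb\ge c\,a^{-1}M^{1/3}(\ep a)^{4/3}(\log M)^{-8/3}=c\,a^{-1/6}(\log M)^{-8/3}.
$$
This exceeds $C_0$ for large $M$.

Finally, the complement of $K_2$ is connected. Choose smooth compact sets $K^{(i)}$ with connected complements, decreasing to $K_2$. The union of the spaces $\V(K^{(i)})$ is dense in $\V(K_2)$. So the flows past $K^{(i)}$ converge to $u_2$ in energy, and hence locally uniformly outside $K_2$. We take $K=K^{(i)}$ with $i$ large. \hfill$\Box$

\section{Failure of the estimate in dimension four and higher}

In this section fields are complex valued. Let $\si=\varrho O$, where $0<\varrho<1$ and $O$ is orthogonal, and put $(\tau u)(x)=O^{-1}u(\si x)$. Let $D$ be an open set with $\si D=D$, and let $B$ be a ball. A \emph{flow in $D\cap B$} is a solenoidal field $u\in H^1(B)$ which vanishes almost everywhere outside $D$, and for which $\De u$ is a gradient in $D\cap B$. We call $D$ \emph{amplifying} if some $u\ne0$ is a flow in $D\cap B$ for every $B$ and satisfies $\tau^ju=\mu u$ for some $j\ge1$ and $|\mu|>1$.

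\begin{lemm}\label{three}
There are a smooth compact set $K$ with connected complement, contained in a shell $\A=\{r_1<|x|<r_2\}\subset\R^3$, and a map $\si$ with $\varrho r_2<r_1$, such that
$$
G=\R^3\setminus\Big(\{0\}\cup\bigcup_{j\in{\bf Z}}\si^jK\Big)
$$
is amplifying.
\end{lemm}

\begin{proof}
By Lemma \ref{pitot} and a translation, there is $K$ with $0\notin K$ such that the real matrix $\Theta e=U_e(0)$ has norm $\theta>1$. By the polar decomposition, we choose $O$ so that $\theta$ is an eigenvalue of $O^{-1}\Theta$. Fix a shell $\A\supset K$.

Let $\mathcal W$ be the orthogonal complement of $\V(K)$ in $\V$. Each $w\in\mathcal W$ is the Stokes potential of a distribution supported on $K$. Hence it is smooth near $0$, and $|\na^iw|\le C_i|x|^{-1-i}\|w\|_\V$ near infinity. For small $\varrho$ and $j\ge1$ it follows that
\begin{equation}\label{tails}
\|\tau^jw-O^{-j}w(0)\|_{C^2(\bar\A)}+\|\tau^{-j}w\|_{C^2(\bar\A)}\le C\varrho^j\|w\|_\V.
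\end{equation}

Let $v\in H^1(\A)$ be solenoidal, with zero flux through spheres. Extending $v$ to an element of $\V$ and projecting, we find a unique $Lv\in\mathcal W$ with $Lv=-v$ on $K$. The map $L$ is bounded, and $Le=U_e-e$ for constant $e$. For $\mu$ near $\theta$ define
$$
\mathcal T_\varrho(\mu)w=L\sum_{j\ne0}\mu^{-j}\tau^jw,\qquad\mathcal T_0(\mu)w=L(\mu O-I)^{-1}w(0).
$$
By \eqref{tails}, these are compact operators on $\mathcal W$, holomorphic in $\mu$, and $\mathcal T_\varrho\to\mathcal T_0$ in norm, uniformly in $\mu$, as $\varrho\to0$.

The equation $w=\mathcal T_0(\mu)w$ means that $w=Le$ with $(\mu O-I)e=(\Theta-I)e$. So $I-\mathcal T_0(\mu)$ fails to be invertible exactly at the eigenvalues of $O^{-1}\Theta$. Take a small closed disc about $\theta$ in $\{|\mu|>1\}$ which contains no other eigenvalue. On its boundary, $(I-\mathcal T_\varrho(\mu))^{-1}$ is uniformly bounded for small $\varrho$. Suppose that this inverse existed in the whole disc, for a sequence $\varrho\to0$. By the maximum principle it would be uniformly bounded at $\theta$, and $I-\mathcal T_0(\theta)$ would be injective. This is false. Hence for small $\varrho$ there are $\mu$ in the disc and $w\ne0$ with $w=\mathcal T_\varrho(\mu)w$.

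Put $u=\sum_{j\in{\bf Z}}\mu^{-j}\tau^jw$. Then $\tau u=\mu u$, $u$ solves the Stokes equations in $G$, and $u=0$ on $K$, hence on every $\si^jK$. Its energy in the $j$th annulus between consecutive scales is $O((|\mu|^2\varrho)^j)$. Taking $|\mu|^2\varrho<1$, we get $u\in H^1_{loc}(\R^3)$. Finally, if $u=0$, then $w$ solves the Stokes equations in $\A$ too, hence in $\R^3$, and so $w=0$. Thus $u\ne0$.
\end{proof}

The next lemma says that amplification is stable. Recall that $J$ is a John domain if each of its points can be joined to a fixed center by a curve $\gamma$, parametrized by arc length, with $\operatorname{dist}(\gamma(s),\pa J)\ge cs$. In a bounded John domain, $\dv z=k$ has a solution $z\in H^1_0(J)$ with $\|\na z\|_2\le C\|k\|_2$ whenever $\int k=0$. The constant is controlled by $n$, $c$ and the size of $J$ \cite{ADM}. By duality the Ne\v cas inequality holds with the same constant.

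\begin{lemm}\label{stable}
Let $D_k\subset\R^n$, $1\le k\le\infty$, be $\si$-invariant open sets with the following properties.

{\rm(a)} Each compact subset of $D_\infty$ lies in $D_k$ for large $k$. Almost every point outside $D_\infty$ lies outside $D_k$ for large $k$.

{\rm(b)} Compactly supported $H^1$ functions which vanish almost everywhere outside $D_k$ belong to $H^1_0(D_k)$.

{\rm(c)} There are $R$, a ball $B^*$ disjoint from $B_1$, and John domains $J_k$ with uniform constants, such that $(D_k\cap B_1)\cup B^*\subset J_k\subset D_k\cap B_R$.

If $D_\infty$ is amplifying, then so is $D_k$ for large $k$.
\end{lemm}

\begin{proof}
Replacing $\si$ by a power, we assume that $\varrho R<1/2$, and that $\tau u=\mu u$, $|\mu|>1$, for a flow $u\ne0$ in $D_\infty$. Let $Y_k\subset H^1(B_R)$ be the space of flows in $D_k\cap B_R$.

By (c), the pressure of $v\in Y_k$ satisfies $\|p-c\|_{L^2(J_k)}\le C\|\na v\|_{L^2(B_R)}$ for some constant $c$. By (b) we may test the equation with $\eta^2\bar v$, where $\eta\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. This gives, uniformly in $k$,
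\begin{equation}\label{cacc}
\|\tau v\|_{H^1(B_R)}^2\le C\|v\|_{H^1(B_R)}\|v\|_{L^2(B_R)}.
\end{equation}
So $\tau$ is a compact operator on each $Y_k$. By (a), weak limits of sequences $v_k\in Y_k$ belong to $Y_\infty$.

We claim that there are $u_k\in Y_k$ with $u_k\to u$ in $H^1(B_R)$. By (a) and (b) there are $v_k\in C_c^\infty(D_k)$ with $v_k\to u$ in $H^1(B_1)$. Solve in $J_k$
$$
\dv z_k=1_{B_1}\dv v_k-c_k1_{B^*},
$$
with $c_k$ chosen to make the mean zero. Then $z_k\to0$ in $H^1$. Let $w_k$ be the projection of $v_k-z_k$, for the form $\int_{B_1}\na\cdot\na$, onto the closure of the solenoidal fields in $C_c^\infty(D_k\cap B_1)$. Then
$$
\|\na w_k\|_2^2=\int\na u\cdot\na\bar w_k+o(1).
$$
Any weak limit $w$ of $w_k$ is solenoidal, supported in $\bar B_1$, and in $H^1_0(D_\infty)$ by (a) and (b). By (c) and scaling, the pressure of $u$ is square integrable on bounded parts of $D_\infty$. Therefore $\int\na u\cdot\na\bar w=0$, and $w_k\to0$ in $H^1$. The fields $u_k=\mu^{-1}\tau(v_k-z_k-w_k)$ prove the claim.

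Take a closed disc about $\mu$ in $\{|\zeta|>1\}$ whose boundary contains no eigenvalue of $\tau$ on $Y_\infty$. On this circle, $(\zeta-\tau)^{-1}$ exists on $Y_k$ and is uniformly bounded for large $k$. Otherwise there would be, along a subsequence, unit vectors $v_k\in Y_k$ and points $\zeta_k$ of the circle with $(\zeta_k-\tau)v_k\to0$. Then \eqref{cacc} would give $\|v_k\|_{L^2}\ge c$, and a weak limit would be an eigenvector in $Y_\infty$ with eigenvalue on the circle.

Suppose that $\tau$ had no eigenvalue on $Y_k$ in the disc, for infinitely many $k$. The maximum principle would give $\|u_k\|\le C\|(\mu-\tau)u_k\|\to0$, contrary to $u\ne0$. So for large $k$ there is an eigenvector in $Y_k$ with eigenvalue of modulus greater than $1$. The eigenvalue equation extends it to all of $\R^n$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm2}.}
\emph{Step 1: an amplifying Lipschitz graph.} Take $K$, $\A$, $\si$ and $G$ from Lemma \ref{three}. Write $x=(x',x'',x_n)\in\R^3\times\R^{n-4}\times\R$, and let $\si$ act on $(x'',x_n)$ as multiplication by $\varrho$. Then $D_\infty=G\times\R^{n-3}$ is amplifying, as we see from the flow $(u(x'),0)$.

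Let $\delta$ be the signed distance to $\pa K$, positive inside $K$. Choose $\delta_0$ so small that the sets $K^s=\{\delta\ge s\delta_0\}$, $|s|\le1$, form a smooth isotopy of $K$ within $\A$. Define
$$
\Phi_0=\max\big(-1,\min(1,\delta/\delta_0)\big)\qquad\mbox{on }\bar\A.
$$
On $\varrho r_2\le|x'|\le r_1$, let $\Phi_0$ be the affine function of $|x'|$ going from $-\varrho$ to $-1$. Extend it by $\Phi_0(\si x')=\varrho\Phi_0(x')$ and $\Phi_0(0)=0$. Then $\Phi_0$ is Lipschitz on $\R^3$, and $G=\{\Phi_0<0\}$. We apply Lemma \ref{stable} to the sets
$$
D_k=\{x_n>k\Phi_0(x')\},\qquad k\mbox{ large}.
$$
Condition (a) holds because $\{\Phi_0=0\}$ is a null set. Condition (b) is standard for Lipschitz graphs. For $D_\infty$ it holds because the boundary is smooth outside $\{x'=0\}$, which has capacity zero.

To check (c), consider the slices $G_t=\{\Phi_0<t\}$. The complement of $G_t$ is a union of sets $\si^jK^{s_j}$, with at most one for each $j$, together with a closed ball centered at $0$ if $t\le0$. This ball contains every shell $\si^j\A$ that it meets. The domains $\A\setminus K^s$ are connected and uniformly smooth.

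Fix $z\in\A\setminus K^{-1}$. Fix a path from $z$ to $\si^{-1}z$ in $\{r_1<|x'|<r_2/\varrho\}$ which avoids $K^{-1}\cup\si^{-1}K^{-1}$. Let $z^*=\si^{-j_0}z$, where $\varrho^{-j_0}r_1>2$. From a point $x'\in G_t\cap B_1$ we move radially outward into the next shell, unless we are already in a shell. We then go within that shell to the copy of $z$, and follow the copies of the fixed path up to $z^*$. (From $x'=0$ we follow all these copies.) This gives a curve $\gamma$ of length $L\in[1,C]$, with $\operatorname{dist}(\gamma(s),\R^3\setminus G_t)\ge cs$, uniformly in $t$ and $x'$.

Now let $x\in D_k\cap B_1$ and $t=x_n/k$, with $t=0$ if $k=\infty$. Then $x'\in G_t$, and $G_t\times\R^{n-4}\times(x_n,\infty)\subset D_k$. So $D_k$ contains the balls of radius $c's$ centered at
$$
\big(\gamma(s),\ (1-s/L)x'',\ x_n+(2-x_n)s/L\big),\qquad0<s\le L.
$$
All these curves end at $(z^*,0,2)$. The union of $D_k\cap B_1$ and all these balls is a John domain as required in (c). Hence $D_k$ is amplifying for some finite $k$, which we fix.

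\emph{Step 2: smoothing.} Regard $\Phi=k\Phi_0$ as a function of $y\in\R^{n-1}$. With a radial mollifier $\rho$, put
$$
\Phi_i(y)=\int\Phi(y+|y|\xi/i)\rho(\xi)\,d\xi.
$$
These functions are uniformly Lipschitz and smooth for $y\ne0$, and they converge to $\Phi$ locally uniformly. Their epigraphs are $\si$-invariant and satisfy (a)--(c). By Lemma \ref{stable}, one of these epigraphs, say $D$, is amplifying.

\emph{Step 3: the stationary solution.} As in the proof of Lemma \ref{stable}, after passing to a power of $\si$, the operator $\tau$ is compact on the space $Y$ of flows in $D\cap B_R$. Its spectral radius $\nu$ is greater than $1$. Let $\kappa+1$ be the largest size of a Jordan block with eigenvalue of modulus $\nu$, and put $\gamma_k=(k+1)^\kappa\nu^k$. Then $\|\tau^k\|_{Y\to Y}\le C\gamma_k$. Some generalized eigenvector satisfies $\|\tau^kU\|_{L^2(B_R)}\ge c\gamma_k$. Since $\tau$ is invertible on the generalized eigenspace, $U$ extends to a flow in all of $D$. Replacing $U$ by its real or imaginary part, we have a real flow with
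\begin{equation}\label{growth}
\limsup_{k\to\infty}\gamma_k^{-1}\|\tau^kU\|_{L^2(B_R)}>0.
\end{equation}
In particular $U$ is unbounded near $0$. By boundary regularity, it is smooth in $\bar D\setminus\{0\}$.

Choose a bounded Lipschitz domain $\Om\subset D$, with $\Om\cap B_R=D\cap B_R$ and $\pa\Om\setminus\{0\}$ smooth. The data $g_0=U|_{\pa\Om}$ are smooth, have zero flux and vanish near $0$. This proves (i).

\emph{Step 4: the nonstationary solution.} The function $\phi_{g_0}$ is bounded, because its Neumann data are. So $|\na\phi_{g_0}|\le C/d$, and $\omega(s)\le C\min(s,1)/\sqrt s$ is bounded.

We claim that for some integer $l$ and all $w\in D(A^l)$,
\begin{equation}\label{coef}
\|\tau^kw\|_{L^2(B_R)}\le C\gamma_k\|A^lw\|_2.
\end{equation}
Here fields on $\Om$ are extended by zero. Suppose that $\|f\|_2\le1$ and $\|\tau^kf\|_{L^2(B_R)}\le b^k$ for all $k$, where $b\le\varrho^{-n/2}$. For $b=\varrho^{-n/2}$ the second condition follows from the first. Let $f_0$ be the part of $f$ outside $B_R$. For $j\ge1$, let $f_j$ be its part in $B_{R\varrho^{j-1}}\setminus B_{R\varrho^j}$. Put $w_j=A^{-1}\PP f_j$. The energy and Poincar\'e inequalities give
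$$
\|\na w_j\|_2\le C(\varrho^{1+n/2}b)^j,\qquad\|\tau^kw_j\|_{H^1(B_R)}\le C\varrho^{k(1-n/2)}\|\na w_j\|_2.
$$
We use the last bound for $j\ge k$. For $j<k$ we use it with $k=j$, together with $\tau^jw_j\in Y$. Summing over $j$,
$$
\|\tau^kA^{-1}\PP f\|_{L^2(B_R)}\le C\sum_{j\le k}\gamma_{k-j}(\varrho^2b)^j.
$$
The right side is at most $C\gamma_k$ if $\varrho^2b<\nu$, and at most $C(\varrho b)^k$ otherwise. Finitely many iterations prove \eqref{coef}.

For $t\ge1$, formula \eqref{sol} gives $u(t)=U+e^{-(t-1)A}w$ with $w\in L^2_\si(\Om)$. We have $\|A^le^{-(t-1)A}w\|_2\to0$ as $t\to\infty$. By \eqref{coef}, the property \eqref{growth} therefore holds for $u(t)$ in place of $U$ when $t$ is large. Since $\gamma_k\to\infty$, the field $u(t)$ is unbounded. This proves (ii). \hfill$\Box$

\begin{thebibliography}{CCK}

\bibitem[AGH]{AGH} K. Abe, Y. Giga and M. Hieber, \emph{Stokes resolvent estimates in spaces of bounded functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

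\bibitem[ADM]{ADM} G. Acosta, R. Dur\'an and M. Muschietti, \emph{Solutions of the divergence operator on John domains}, Adv. Math. 206 (2006).

\bibitem[BS]{BS} R. Brown and Z. Shen, \emph{Estimates for the Stokes operator in Lipschitz domains}, Indiana Univ. Math. J. 44 (1995).

\bibitem[CC1]{CC1} T. Chang and H. J. Choe, \emph{Maximum modulus estimate for the solution of the nonstationary Stokes equations}, arXiv:1203.6521.

\bibitem[CC2]{CC2} T. Chang and H. J. Choe, \emph{Quasi-maximum modulus principle for the Stokes equations}, arXiv:1308.1458.

\bibitem[CCK]{CCK} T. Chang, H. J. Choe and K. Kang, \emph{On maximum modulus estimates of the Navier--Stokes equations with nonzero boundary data}, SIAM J. Math. Anal. 50 (2018).

\bibitem[DK]{DK} B. Dahlberg and C. Kenig, \emph{$L^p$ estimates for the three-dimensional systems of elastostatics on Lipschitz domains}, in Analysis and Partial Differential Equations, Dekker, 1990.

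\bibitem[DM]{DM} M. Dindo\v s and M. Mitrea, \emph{The stationary Navier--Stokes system in nonsmooth manifolds: the Poisson problem in Lipschitz and $C^1$ domains}, Arch. Ration. Mech. Anal. 174 (2004).

\bibitem[FKV]{FKV} E. Fabes, C. Kenig and G. Verchota, \emph{The Dirichlet problem for the Stokes system on Lipschitz domains}, Duke Math. J. 57 (1988).

\bibitem[Ga]{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem[GS]{GS} J. Geng and Z. Shen, \emph{Resolvent estimates in $L^\infty$ for the Stokes operator in nonsmooth domains}, Invent. Math. 243 (2026), 657--701.

\bibitem[JK]{JK} D. Jerison and C. Kenig, \emph{The Neumann problem on Lipschitz domains}, Bull. Amer. Math. Soc. 4 (1981).

\bibitem[MS]{MS} V. Maz'ya and T. Shaposhnikova, \emph{Recent progress in elliptic equations and systems of arbitrary order with rough coefficients in Lipschitz domains}, arXiv:1010.0480.

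\bibitem[MW]{MW} M. Mitrea and M. Wright, \emph{Boundary value problems for the Stokes system in arbitrary Lipschitz domains}, Ast\'erisque 344 (2012).

\bibitem[PV]{PV} J. Pipher and G. Verchota, \emph{The Dirichlet problem in $L^p$ for the biharmonic equation on Lipschitz domains}, Amer. J. Math. 114 (1992).

\bibitem[Sh1]{Sh1} Z. Shen, \emph{A note on the Dirichlet problem for the Stokes system in Lipschitz domains}, Proc. Amer. Math. Soc. 123 (1995).

\bibitem[Sh2]{Sh2} Z. Shen, \emph{Resolvent estimates for the Stokes operator in a three-dimensional Lipschitz domain}, arXiv:2609.02552.

\end{thebibliography}

\end{document}
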